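\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\pp{{\mathcal P}}
\def\LL{{\mathcal L}}
\def\kk{{\mathcal K}}
\def\uu{{\mathcal U}}
\def\cc{{\mathcal C}}
\def\dd{{\mathcal D}}
\def\bb{{\mathcal B}}
\def\zz{{\mathcal Z}}
\def\II{{\mathcal I}}
\def\sA{{\sf A}}
\def\sB{{\sf B}}
\def\bu{{\bf u}}
\def\bw{{\bf w}}
\def\ep{\epsilon}
\def\Cor{{\rm Cor}}
\def\dist{{\rm dist}}
\def\endofproof{\hfill\rule{6pt}{6pt}\medskip}
\newcommand{\stm}[1]{\bigskip\noindent{\bf #1}}
\newcommand{\pf}[1]{\medskip\noindent{\it #1}}

\begin{document}

\begin{center}
{\large\bf The rate of mixing of Gibbs measures\\ for contact Anosov flows of finite smoothness}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\footnotesize
\noindent{\bf Abstract.} For every Gibbs measure of a $C^2$ contact Anosov flow we prove that correlations of H\"older observables are $O(e^{-K\sqrt t})$ for all $K$. The exponent $1/2$ is optimal: for every finite $r$ and in every odd dimension $\geq5$ we construct a $C^r$ contact Anosov flow with a Gibbs measure whose correlations are not $O(e^{-\sqrt t\log t})$. In particular, the hypothesis on Pesin sets in Stoyanov's theorem on exponential mixing cannot be removed.\par}

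\section{Introduction and Results}

\subsection{Introduction}

Gibbs measures of Anosov diffeomorphisms mix exponentially fast. A flow has no hyperbolicity in the time direction, and its rate of mixing depends on how far the strong stable and unstable foliations are from being jointly integrable. Chernov \cite{Ch} obtained the bound $e^{-c\sqrt t}$ for the smooth measure of contact Anosov flows in dimension three. Dolgopyat \cite{D} proved exponential decay for all Gibbs measures of geodesic flows on negatively curved surfaces, and Liverani \cite{L} did so for the volume of $C^4$ contact Anosov flows in any dimension.

For general Gibbs measures in higher dimensions, Stoyanov \cite{St1}, \cite{St2} proved exponential decay for $C^5$ contact Anosov flows under one extra hypothesis: the measure must admit a Pesin set with exponentially small tails. Gou\"ezel and Stoyanov \cite{GS} derived this hypothesis from exponential large deviations for the Lyapunov exponents. They left open whether these deviation bounds can fail for a contact Anosov flow, and whether exponential mixing holds without them. The preprint \cite{St3} states exponential mixing for all Gibbs measures of all $C^5$ contact Anosov flows. For $C^\infty$ flows, see Tsujii and Zhang \cite{TZ} in dimension three and the recent preprint of Wu \cite[Theorem C]{W} in all dimensions.

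We show that in finite smoothness the extra hypothesis cannot be dropped, and we determine, up to a logarithm in the exponent, the rate which holds without it. Our examples contradict Theorem 1.1 of \cite{St3} as stated there. They do not conflict with the results for $C^\infty$ flows.

In the examples the Gibbs measure has small entropy, and its least positive Lyapunov exponent is much smaller than the others. Generically, a set of stable manifolds of positive measure then lies in a $C^{r+1}$ submanifold of one more dimension, and likewise for unstable manifolds. Near a homoclinic orbit which exchanges the slow direction with a fast one, a $C^{r+1}$-small perturbation makes the intersection of these two submanifolds isotropic. The orbits passing there about once in $P$ steps behave like a suspension with a locally constant roof, and they carry all but $O(\log P/P)$ of the pressure. Such a perturbation could destroy the gap between the exponents. We therefore follow it by a random perturbation which secures the gap, and iterate.

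Several ideas come from earlier work. The cancellation mechanism in the upper bound is Dolgopyat's, and Sect.~7 follows the treatment of the slowest Lyapunov direction in \cite[Sect.~8]{St1}. Slow mixing under locally constant roofs goes back to Ruelle \cite{R} and Pollicott \cite{Po}. Oseledets directions are exchanged in \cite{BV}, and \cite{GS} contains a continuous cocycle without exponential large deviations. Lemma 5.2 is a non-uniform relative of the centre manifold theorem of Bonatti and Crovisier \cite{BC}, and Sect.~8.4 uses the transversality method (cf.\ \cite{PoS}).

Sects.~2 and 3 contain background and the non-integrability lemma behind the upper bound. Sect.~4 describes a model flow and states a lemma on its random perturbations. The central construction is in Sect.~5, and the theorems are proved in Sect.~6. The two lemmas just mentioned are proved in Sects.~7 and 8.

\subsection{Statement of results}

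Let $M$ be a closed connected $C^\infty$ manifold of dimension $2d+1$. A {\it $C^r$ contact Anosov flow} $\phi_t$ is an Anosov flow whose generator is $C^r$ and is the Reeb field of a $C^r$ contact form $\omega$. Given a H\"older function $F$ on $M$ with Gibbs measure $\nu_F$, set
$$\Cor_t(A,B)=\int A\cdot(B\circ\phi_t)\,d\nu_F-\int A\,d\nu_F\int B\,d\nu_F .$$

\stm{Theorem 1.1.} {\it Let $\phi_t$ be a $C^2$ contact Anosov flow and let $F$ be H\"older continuous. For every $\alpha\in(0,1]$ and every $K>0$ there is $C>0$ such that}
$$|\Cor_t(A,B)|\leq C\,e^{-K\sqrt t}\,\|A\|_\alpha\|B\|_\alpha\ ,\qquad A,B\in C^\alpha(M),\ t\geq0 .$$

\stm{Theorem 1.2.} {\it Let $r,d\geq2$ be integers and let $\varpi(t)\to\infty$ as $t\to\infty$. Let $M$ be the unit tangent bundle of a closed oriented hyperbolic manifold of dimension $d+1$. There exist a $C^r$ contact Anosov flow on $M$, a H\"older function $F$ and $A,B\in C^\infty(M)$ such that}
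$$\limsup_{t\to\infty}\ e^{\varpi(t)\sqrt{t\log t}}\,|\Cor_t(A,B)|=\infty .$$

Thus in no finite class of smoothness can $\sqrt t$ in Theorem 1.1 be replaced by a higher power of $t$. For $d=1$ the hypothesis of \cite{St1} always holds, by \cite{GS}, so the restriction $d\geq 2$ is necessary. By \cite[Sect.~1.3]{GS}, which relies on Stoyanov's theorem, exponential large deviations for all exponents imply exponential mixing. Hence these deviation bounds fail in our examples with $r\geq5$, and both questions from \cite{GS} are answered. We do not close the gap of a factor $\sqrt{\log t}$ between the two theorems. Nor do we obtain examples with $F=0$ or with Riemannian geodesic flows.

Theorem 1.1 is derived from a spectral estimate. Code the flow as in Sect.~2. After adding coboundaries, the return time $\tau$ and the potential $g$ of the induced Gibbs measure are functions on the one-sided shift, Lipschitz for the usual metric with some parameter $\theta\in(0,1)$, and $\sum_{\sigma v=w}e^{g(v)}=1$. Set
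$$\LL_sh(w)=\sum_{\sigma v=w}e^{g(v)-s\tau(v)}h(v)\ ,\qquad\|h\|_{\theta,b}=\|h\|_0+|h|_\theta/|b| ,$$
where $|h|_\theta$ is the Lipschitz constant.

\stm{Theorem 1.3.} {\it Under the assumptions of Theorem 1.1 there is $B_0>0$ such that, with $N=\lceil B_0\log|b|\rceil$, for every $K>0$ we have}
$$\sup_{|a|\leq K/\log|b|}\|\LL_{a+ib}^{4N}\|_{\theta,b}\longrightarrow0\qquad\mbox{\it as }|b|\to\infty .$$

\section{Preliminaries}

For the standard facts below see \cite{B}, \cite{BR}, \cite{KH} and \cite{PP}. The letters $c,C$ denote positive constants which may change from line to line.

A contact Anosov flow is topologically mixing. Fix a Markov family of small size, with rectangles $R_a$ inside disjoint smooth transversal coordinate discs $D_a$, and set $D=\cup D_a$. We may assume that the associated subshift $(\Sigma,\sigma)$ is mixing. Let $z(x)\in R_{x_0}$ be the point coded by $x\in\Sigma$, let $z_i(x)=z(\sigma^ix)$, and let $\tau(x)\in[\tau_0,1]$ be the return time. An orbit meets the interiors of the rectangles only at its points $z_i(x)$. We write $\tau_n$ for Birkhoff sums, $x_I$ for the restriction of $x$ to an interval $I$, and $[w]$ for the cylinder of a word $w$.

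The measure $\nu_F$ is the image of $\mu\times ds/\bar\tau$ under $(x,s)\mapsto\phi_s(z(x))$, where $\mu$ is a Gibbs measure on $\Sigma$ and $\bar\tau=\int\tau\,d\mu$. For admissible words $vw$ we have $\mu[vw]\asymp\mu[v]\mu[w]$.

We denote by $\pp$ the local Poincar\'e map from $D_{x_i}$ to $D_{x_{i+1}}$, the sequence $x$ being clear from the context. It satisfies $\pp^*\omega-\omega=d\tau$, so it is symplectic. Stable and unstable manifolds are always those of $\pp$ in $D$. They are Lagrangian, with tangent spaces $E^s$ and $E^u$.

Fix a small $\varepsilon_0>0$. An orbit segment $(\zeta_t)$ {\it follows $x$ on} $[i,j]$ if it stays within $\varepsilon_0$ of $(z_t(x'))$ for some $x'$ agreeing with $x$ on $[i,j]$. There is $c_0\in(0,1]$, depending only on the rate of hyperbolicity, such that in this case
\begin{equation}\label{follow}
|\zeta_t-z_t(x)|\leq C\big(e^{-c_0(t-i)}+e^{-c_0(j-t)}\big)\ ,\qquad i\leq t\leq j ,
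\end{equation}
and $\zeta_i$ is within $Ce^{-c_0(j-i)}$ of the local stable manifold of $z_i(x)$. Also, $z,\tau,E^u,E^s$ vary by at most $Ce^{-c_0n}$ among sequences agreeing on $[-n,n]$.

\stm{Lemma 2.1.} {\it Let $R^\circ$ be a compact set of interior points of the rectangles. There is $C_0\geq1$ with the following property. If $n\geq1$, $0\leq n_1,n_2\leq n$ and $z_{-n_1}(x),z_{n_2}(x)\in R^\circ$, then every $\zeta\in D$ with $|\zeta-z(x)|<e^{-C_0n}$ is an interior point of $R_{x_0}$, and all its codes agree with $x$ on $[-n_1,n_2]$.}

\pf{Proof.} For large $C_0$ the orbit of $\zeta$ follows $x$ on $[-n_1,n_2]$, and its two end points lie in $R_{x_{-n_1}}$ and $R_{x_{n_2}}$. Attach to $x_{[-n_1,n_2]}$ a past of the first end point and a future of the second. By expansiveness the resulting sequence codes $\zeta$. So the whole open ball has codes with this itinerary. Sequences which are the only code of their point are dense in $\Sigma$, so no other itinerary occurs in the ball. \endofproof

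Write $x=y.w$, where $y$ is the past and $w=x_{[0,\infty)}$. For two pasts $y,y'$ and two futures $w,w'$ with $w_0=w'_0$, the {\it temporal distance} is
$$\Delta(y,y';w,w')=\sum_{n\in\Z}\big[\tau(\sigma^n(y.w))-\tau(\sigma^n(y.w'))-\tau(\sigma^n(y'.w))+\tau(\sigma^n(y'.w'))\big].$$
Adding a coboundary to $\tau$ does not change it. Integrating $\pp^*\omega-\omega=d\tau$ along stable and unstable paths gives
\begin{equation}\label{area}
\Delta=\pm\oint\omega ,
\end{equation}
where the loop in $D$ joins the four points along local stable and unstable manifolds.

\section{Lyapunov exponents and non-integrability}

Let $0<\chi_1\leq\dots\leq\chi_d$ be the positive Lyapunov exponents of $d\pp$ with respect to $\mu$, repeated according to multiplicity. Set
$$\Theta_n(x)=\|d\pp^{-n}|_{E^u(z_n(x))}\|\leq Ce^{-c_0n},$$
and let $\Theta^{(2)}_n(x)$ be the norm of the second exterior power of the same map. These are submultiplicative, with exponents $-\chi_1$ and $-\chi_1-\chi_2$. Since $d\omega$ identifies $E^s$ with the dual of $E^u$, time reversal changes them by bounded factors. By Oseledets' theorem, for almost every $x$,
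\begin{equation}\label{osel}
\log\Theta_{j-i}(\sigma^ix)=-\chi_1(j-i)+o(|i|+|j|)\ ,\qquad i\leq j .
\end{equation}

We will use Lyapunov charts \cite{BP} in the following form. Suppose that $\chi_1<2$ and $\chi_2>\Lambda$, where $\Lambda\geq10$, and let $\ep>0$. There are a measurable function $\ell$ with $|\ell\circ\sigma-\ell|\leq\ep$ and norms $|v|\leq|v|_x\leq e^{\ell(x)}|v|$ with the properties below. Call the sum of the Oseledets spaces of $\chi_2,\dots,\chi_d$ {\it fast}. Let $\kk_x$ be the cone of vectors whose fast component is at least as long in $|\cdot|_x$ as the remaining component, and let $\frac12\kk_x$ be the cone of half that aperture. The {\it chart of $x$} is the ball of radius $e^{-\ell(x)}$ about $z(x)$. If $\zeta,\zeta'$ lie in it, $\delta=\zeta-\zeta'$ and $\delta'=\pp\zeta-\pp\zeta'$, then
\begin{align}
\delta\in\kk_x&\ \Longrightarrow\ \delta'\in\tfrac12\kk_{\sigma x}\ \mbox{ and }\ |\delta'|_{\sigma x}\geq e^\Lambda|\delta|_x ,\label{cone1}\\
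\delta'\notin\kk_{\sigma x}&\ \Longrightarrow\ \delta\notin\kk_x\ \mbox{ and }\ |\delta'|_{\sigma x}\leq e^3|\delta|_x .\label{cone2}
\end{align}
The same holds for tangent vectors at points of the chart. We may take $\ell\geq m$ for any given measurable function $m$ with $m(\sigma^jx)=o(|j|)$ almost everywhere.

The next lemma needs no assumption on the exponents. It is proved in Sect.~7.

\stm{Lemma 3.1.} {\it For every $\eta>0$ there is an integer $k$ with the following property. If $|b|$ is large, then for all $x=y.w$ outside a set of measure $\eta$ there are an integer $n$, a sub-cylinder $\dd$ of $[w_0\dots w_n]$ of co-length $k$ and a word $v$ of length $k$ such that, for all $w'\in\dd$,
$$|e^{ib\Delta(y,y';w,w')}-1|\leq\eta\quad\mbox{if $y'$ and $y$ have the same last $k$ symbols},$$
$$|e^{ib\Delta(y,y';w,w')}+1|\leq\eta\quad\mbox{if $y'$ ends with $v$}.$$
Here $vw$ is admissible, and $n\to\infty$ uniformly as $|b|\to\infty$.}

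\section{A model flow and its perturbations}

Here and in Sects.~5, 6.2 and 8, $M$ is as in Theorem 1.2, and we may assume $r\geq3$. We write $q=(q_1,q')$ and $p=(p_1,p')$ in $\R\times\R^{d-1}$.

\subsection{Kicks}

Take Darboux coordinates on the discs, so that $d\omega|_D=dp\wedge dq$. In a flow box $D\times[0,s_0]$ we have $\omega=ds+\omega|_D$. Let $H_t$, $0\leq t\leq1$, be a smooth Hamiltonian supported in the interiors of the rectangles, and let $t(s)$ increase from $0$ to $1$ inside $(s_0/2,s_0)$. If $H$ is $C^1$-small, then
$$\omega'=\omega-H_{t(s)}\,t'(s)\,ds$$
is a contact form, and $\|\omega'-\omega\|_{C^j}\leq C(s_0,j)\|H\|_{C^j}$. The kernel of $d\omega'$ is spanned by $\partial_s+t'(s)(\partial_pH\,\partial_q-\partial_qH\,\partial_p)$. So $\pp$ is precomposed with the time-one map of $H$. We call this a {\it kick}. The box $D\times[0,s_0/2]$ remains available for later kicks.

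By structural stability the Reeb flows of nearby forms are coded by the same $\Sigma$, with nearby rectangles in the same discs, and the constants of Sect.~2 are uniform. Moreover, if the $i$th map along $x$ is changed near $z_i(x)$ by at most $\ep_i$ in $C^1$, then
\begin{equation}\label{stab}
z(x)\mbox{ and }E^u(z(x))\mbox{ move by at most }C\sum_i\ep_ie^{-c_0|i|}.
\end{equation}
The duration of an orbit segment is the integral of the contact form over it, and the segment is tangent to the kernel of the differential of that form. Hence for the kicks $\varepsilon H$ with $H$ autonomous,
\begin{equation}\label{var}
\partial_\varepsilon\tau_n(x)=-\sum_{i=0}^{n-1}H(z_i(x))+\omega(\partial_\varepsilon z_n(x))-\omega(\partial_\varepsilon z_0(x)).
\end{equation}

\subsection{The model}

Fix a Markov family for the geodesic flow and a periodic point $o$ in the interior of a rectangle. Denote by $\gamma$ both its orbit and the word coding one period. By Lemma 2.1, $\gamma$ and all orbits homoclinic to it avoid the boundaries of the rectangles. Let $\lambda\in(1,e^{|\gamma|}]$ be the expansion factor over one period, where $|\gamma|$ is the length of the word.

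\stm{Lemma 4.1.} {\it For each $\Lambda\geq1$ there is a $C^\infty$ contact form $\omega_*$ whose Reeb flow is Anosov and is coded by $\Sigma$, with $c_0$ independent of $\Lambda$, such that in Darboux coordinates centred at $o$ the following hold.}

(a) {\it Near $o$ the return map along $\gamma$ is $(q,p)\mapsto(\sA q,\sA^{-1}p)$, where $\sA={\rm diag}(\lambda,\lambda_*,\dots,\lambda_*)$ and $\lambda_*=e^{2\Lambda|\gamma|}$.}

(b) {\it There are two orbits $\Gamma_0,\Gamma_1$ homoclinic to $\gamma$. The orbit $\Gamma_i$ has a transition from a point $(q^i,0)$ to a point $(0,p^i)$, given near $(q^i,0)$ by
$$(q^i+q,p)\mapsto(\sB_iq,\ p^i+\sB_i^{-T}p).$$
The formula in {\rm(a)} holds near all earlier and later loops. Moreover $(\sB_0^{-1})_{11}=0$ and $(\sB_1^{-1})_{11}\neq0$.}

\pf{Proof.} Choose coordinates whose axes at $o$ are orthonormal bases of $E^u$ and $E^s$. Let ${\mathcal S}$ be the set of matrices $E\oplus E^{-T}$ with $\det E>0$ and $\|E^{-1}\|\leq1$. It is path connected and closed under products.

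A symplectic germ at a fixed point with derivative close to the identity is the germ of a $C^1$-small Hamiltonian diffeomorphism with arbitrarily small support: cut off its generating function. Now let the derivative be any element of ${\mathcal S}$. Join it to the identity in ${\mathcal S}$ by small steps, and support each step in the region where the composition of the previous ones is linear. This realizes the germ by a kick with arbitrarily small support, whose derivative is everywhere as close as we wish to a fixed compact subset of ${\mathcal S}$.

Matrices in ${\mathcal S}$ preserve the cone $|v^s|\leq|v^u|$ and do not decrease $|v^u|$. Their inverses have the symmetric property. Between two crossings of $D$ the geodesic flow strictly contracts this cone and multiplies $|v^u|$ by $e^t$. So such kicks near $o$ leave the flow Anosov, with rate at least $1/2$ per unit time. They move points arbitrarily little and are joined to the identity through kicks of the same kind, so structural stability carries the Markov family along.

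The derivative of the original return map at $o$ is $\lambda O\oplus\lambda^{-1}O$ with $O\in SO(d)$. One kick at $o$ therefore gives (a). On a homoclinic orbit choose $(q^i,0)$ and $(0,p^i)$ very close to $o$. At the first point $E^u$ is horizontal and $E^s$ is almost vertical. At the second, $E^s$ is vertical and $E^u$ is almost horizontal. Small shears at these points make the derivative of the transition block diagonal (we prolong the transition by one loop to include the second shear). A rotation $O'\oplus O'$ at the first point gives $\sB_i^{-1}e_1$ any prescribed direction, and a germ tangent to the identity makes the transition affine. \endofproof

{\bf Fix} $\Lambda=10^4r/c_0$ and the form $\omega_*$, and set $\Gamma=\gamma\cup\Gamma_0$. Fix a small closed ball $B_*$ about $(q^1,0)$, lying in the interior of a rectangle and disjoint from $\Gamma$. Let $\uu$ be a small open $C^{r+1}$ ball about $\omega_*$. Fix a central word $\bu$ of the code of $(q^1,0)$, so long that, for all forms in $\uu$, $z(x)\in\frac12B_*$ whenever $\bu$ is centred at position $0$ of $x$. Then $\bu$ does not occur in the codes of $\Gamma$. We use Lemma 2.1 with $R^\circ$ containing $B_*$ and the points of $\Gamma$ in the rectangles.

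\subsection{The measure}

Call $x$ {\it $n$-plain on} an interval $I$ if the subwords of length $n$ of $x_I$ are pairwise distinct and each contains $\bu$.

\stm{Lemma 4.2.} {\it After shrinking $\uu$, there is $c>0$ such that for every large integer $\beta$ some Lipschitz potential $F_*$ of the model flow has zero pressure and induces a measure $\mu$ on $\Sigma$ with the following properties.}

(a) $h_\mu(\sigma)\leq c_0/100$.

(b) {\it For $n\geq\beta^2$, the set of $x$ which are not $n$-plain on $I$ has measure at most $|I|^2e^{-cn}$.}

(c) {\it For $N_0=\beta^8$ and every form in $\uu$,}
$$\int\log\Theta_{N_0}\,d\mu\geq-1.3\,N_0\ ,\qquad\int\log\Theta^{(2)}_{N_0}\,d\mu\leq-(\Lambda+2)N_0 .$$

\pf{Proof.} For large $T$, let $\Sigma_1$ consist of the sequences which repeat the transition of $\Gamma_1$, with $T$ or $T+1$ loops $\gamma$ between consecutive transitions. This is a transitive subshift of finite type, of positive entropy less than $c_0/200$, in which $\bu$ occurs with bounded gaps.

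As $T\to\infty$, the matrix $\lambda^T\sA^{-T}\sB_1^{-1}$ tends to a rank one matrix with eigenvector $e_1$ and eigenvalue $(\sB_1^{-1})_{11}\neq0$. So the inverse derivative on $E^u$ over one excursion preserves a cone about $e_1$, and multiplies lengths in that cone by at least $c\lambda^{-T}$. Its second exterior power has norm at most $C\lambda_*^{-T}$. These conditions are open. Thus we can fix $T$ and $\uu$ so that, for large $n$,
\begin{equation}\label{horse}
\Theta_n(x)\geq e^{-1.2n}\ ,\quad\Theta^{(2)}_n(x)\leq e^{-(\Lambda+3)n}\quad\mbox{if $x_{[-n,2n]}$ is a word of $\Sigma_1$.}
\end{equation}

Let $K_1$ be the invariant set of the model flow coded by $\Sigma_1$, and $h_1>0$ its topological entropy. Set $F_*=-\beta\,\dist(\cdot,K_1)-{\rm Pr}_\beta$, where the constant ${\rm Pr}_\beta\geq h_1$ makes the pressure zero. The induced potential $f$ has H\"older norm $O(\beta)$, so $\mu[x_{[0,n)}]=e^{f_n(x)+O(\beta)}$. Fix a length which determines $\Sigma_1$, and call a word of that length {\it forbidden} if it does not occur in $\Sigma_1$. We have $f\leq-h_1\tau$ everywhere. By compactness, $f\leq-h_1\tau-c\beta$ where the central word is forbidden.

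Given the preceding symbols, any prescribed $n$ symbols have probability at most $e^{C\beta-h_1\tau_0n}$. This bounds the probability of a repetition at two given positions. A word of length $n$ without $\bu$ has at least $cn$ forbidden subwords, so all such words together have measure at most $e^{C\beta+Cn-c\beta n}$. This proves (b).

Let $\delta$ be the probability that the central word is forbidden. A word of length $n$ with at most $2\delta n$ forbidden subwords splits into $O(\delta n+1)$ single symbols and words of $\Sigma_1$. The sum of $e^{-h_1\tau_k}$ over the words of $\Sigma_1$ of any length $k$ is bounded. Counting the splittings gives $h_\mu(\sigma)-h_1\bar\tau\leq C\delta\log(2/\delta)$. Hence
$$0=h_\mu(\sigma)+\int f\,d\mu\leq C\delta\log(2/\delta)-c\beta\delta ,$$
and $\delta\leq2e^{-c\beta}$. Now (c) follows from (\ref{horse}), since $N_0\delta\to0$. Part (a) follows from the upper semicontinuity of entropy. \endofproof

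We use the same measure $\mu$ on $\Sigma$ for all forms in $\uu$. By (c), $\chi_1+\chi_2\geq\Lambda+2$ for each of them.

\subsection{Good forms}

A form in $\uu$ is {\it admissible} if it is obtained from $\omega_*$ by finitely many $C^\infty$ kicks whose supports miss $\Gamma$. Then Lemma 4.1(a) and the part of Lemma 4.1(b) concerning $\Gamma_0$ remain true in a neighbourhood of $\Gamma$. Near $o$ let $V$ be the subspace $\{dq_1=0,\ dp=0\}$. If the future of $x$ begins with $\gamma$, let $\hat x$ be the sequence with the same future and with past $\gamma^\infty$.

An admissible form is {\it good} if the following conditions, and their analogues for the reversed flow, hold.

\medskip
(G1) $\chi_1<2$. Consequently $\chi_2>\Lambda$.

(G2) There is a measurable function $m(x)$, finite and satisfying $m(\sigma^jx)=o(|j|)$ almost everywhere, with this property. If $m\geq\max\{m(x),m(x')\}$, the sequences $x,x'$ agree on $[-m,-1]$, and $x_0\neq x'_0$, then
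$$|z_{-m}(x)-z_{-m}(x')|\geq e^{-11m}.$$

(G3) For almost every $x$ whose future begins with sufficiently many copies of $\gamma$, no non-zero vector $v\in V$ at $z(\hat x)$ satisfies $|d\pp^nv|=O(e^{3n})$ as $n\to\infty$.

\stm{Lemma 4.3.} {\it For $a\in(0,1/2)$ there is a random $C^\infty$ Hamiltonian $H$ supported in $B_*$, with $\|H\|_{C^j}\leq C(j)\,a$ for all $j$, with the following property. Let $\omega$ be admissible, and suppose that all the forms obtained from $\omega$ by the kick $H$ lie in $\uu$. Then for these forms and every $N\geq N_0$,
\begin{equation}\label{rand}
\E\,\chi_1\leq-\frac1N\,\E\int\log\Theta_N\,d\mu+C_1\frac{\log(1/a)+\sqrt N}{N} ,
\end{equation}
where $C_1$ does not depend on $\omega,a,N,\beta$. Almost surely, the kicked form is good if $\chi_1<2$.}

\medskip
The proof is given in Sect.~8. Apply the lemma to $\omega_*$, with a fixed small $a$ and $N=N_0$. For large $\beta$, Lemma 4.2(c) gives $\E\chi_1\leq1.4$, so a good form exists. {\bf Fix such a $\beta$ and the corresponding $\mu$.}

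\section{Construction of an almost integrable set}

Throughout this section $\omega$ is a fixed good form, and constants may depend on it.

\subsection{Choice of constants and of two sets of positive measure}

Set $\ep_1=1/(4C_0)$ and $\ep=(c_0\ep_1/100)^2$. Take Lyapunov charts for both time directions, with $\ell\geq m$.

For almost every $x$ as in (G3), the points $z_t(\hat x)$ lie in the charts of $\sigma^tx$ for all large $t$. The compact sets of unit vectors $v\in V$ with $d\pp^tv\notin{\rm Int}\,\kk_{\sigma^tx}$ then decrease, by (\ref{cone1}). Their intersection is empty by (\ref{cone2}) and (G3). Thus $d\pp^tV\subset\frac12\kk_{\sigma^tx}$ for all large $t$.

Choose a set $X^+$ of positive measure on which $\ell\leq\ell_0$, this inclusion holds for $t\geq k_1$, and $z(\hat x)$ lies in a small ball about $o$ where the return map is linear. Take $k_1$ so large that the term $Ce^{-c_0t}$ of (\ref{follow}) is less than $\frac12e^{-\ell_0-\ep t}$ for $t\geq k_1$. There is a small $\varepsilon_2>0$ such that for $x\in X^+$ and $\zeta,\zeta'$ within $3\varepsilon_2$ of $z(\hat x)$,
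\begin{equation}\label{enter}
\angle(\zeta-\zeta',V)\leq\varepsilon_2\ \Longrightarrow\ \pp^{k_1}\zeta-\pp^{k_1}\zeta'\in\kk_{\sigma^{k_1}x} ,
\end{equation}
and likewise for tangent vectors. Finally take $k_0$ large compared with all these constants, and shrink $X^+$ so that its elements agree on $[0,k_0]$. The points $z(\hat x)$, $x\in X^+$, are then within $\varepsilon_2$ of each other. Define $X^-$ in the same way for the reversed flow, with the same constants.

\stm{Lemma 5.1.} {\it Let $k\geq k_0$ and $m=\lceil\sqrt\ep\,k\rceil$. Suppose that $x,x'$ agree on $[j-2m,j)$, that $x_j\neq x'_j$, and that $\ell(\sigma^jx),\ell(\sigma^jx')\leq2\ep k$. If $(\zeta_t)$ and $(\zeta'_t)$ follow $x$ and $x'$ respectively on $[j-k,j+k]$, then $\delta_t=\zeta_t-\zeta'_t$ satisfies}
$$|\delta_{j-m}|\geq e^{-12m}\ ,\qquad\delta_{j-m}\notin\kk_{\sigma^{j-m}x}.$$

\pf{Proof.} By (G2) and (\ref{follow}), $|\delta_{j-m}|\geq e^{-11m}-Ce^{-c_0(k-m)}\geq e^{-12m}$. For $j-m\leq t\leq j-m/2$, both points are within $Ce^{-c_0m/2}<e^{-3\ep k}$ of $z_t(x)$. So they lie in the chart of $\sigma^tx$, and $|\delta_t|_{\sigma^tx}\leq2$. If $\delta_{j-m}$ were in the cone, (\ref{cone1}) would make this norm exceed $e^{\Lambda m/3-12m}>2$. \endofproof

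\subsection{A smooth graph containing the stable manifolds}

\noindent{\bf Lemma 5.2.} {\it Let $c_1=c_0/40$. For each large $P$ there is a $C^\infty$ map $h:\R^{1+d}\to\R^{d-1}$, with $C^{r+1}$ norm bounded independently of $P$, such that
$$|q'-h(q_1,p)|\leq e^{-c_1\Lambda P}$$
whenever $x\in X^+$ and the point $(q,p)$ is within $\varepsilon_2/4$ of $z(\hat x)$ and follows $x$ on $[0,P]$.}

\pf{Proof.} Set $\pi(q,p)=(q_1,p)$. Let $Z_n$ be the set of points which, for some $x\in X^+$, are within $\varepsilon_2$ of $z(\hat x)$ and follow $x$ on $[0,n]$. These sets decrease. Let $Z$ be the union over $x\in X^+$ of the parts of the local stable manifolds of $z(\hat x)$ lying within $\varepsilon_2/2$ of $z(\hat x)$.

\medskip\noindent{\bf Step 1.} {\it If $\zeta,\zeta'\in Z_n$ and $\pi\zeta=\pi\zeta'$, then $|\zeta-\zeta'|\leq Ce^{-\Lambda n/4}$.}

Let the points follow $x$ and $x'$, and let $\delta_t$ be the difference of their orbits. By (\ref{enter}), $\delta_{k_1}\in\kk_{\sigma^{k_1}x}$. Suppose that the futures of $x,x'$ first differ at $j\leq n/2$. Then $j>k_0$, and Lemma 5.1 applies with $k=j$. By (\ref{follow}) both orbits lie in the charts along $x$ for $k_1\leq t\leq j-m$. So $\delta_{j-m}$ is in the cone by (\ref{cone1}), contrary to that lemma. Hence $x,x'$ agree on $[0,n/2]$. Then (\ref{cone1}) applies for $k_1\leq t\leq n/4$ and gives the claim.

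\medskip\noindent{\bf Step 2.} {\it Let $\rho_n=e^{-7n}$, with $n$ large. For each $\zeta\in Z$, the set $Z_n$ contains the graph of a map on the ball $B(\pi\zeta,\rho_n)$ whose derivatives of any order $j$ are $O(\rho_n^{-j})$.}

The space $\{dp=0\}$ has dimension $d$, so it contains a unit vector $v$ at $\zeta$ such that $d\pp^nv$ has no fast component. By (\ref{cone2}), $|d\pp^nv|\leq Ce^{3n}$ and $d\pp^{k_1}v$ is outside the cone. By (\ref{enter}), $|dq_1(v)|\geq c$.

The orbit segments near $(\pp^t\zeta)_{0\leq t\leq n}$ are parametrized by the initial coordinate $p$ and the $E^u$-component of the final displacement. By uniform hyperbolicity and the implicit function theorem in the space of bounded sequences, the size of the domain and the bounds on all derivatives of this parametrization do not depend on $n$. Restrict the second parameter to the line spanned by the $E^u$-component of $d\pp^nv$, with arc length $s$. At the centre the initial point satisfies $|\partial_sq_1|\geq ce^{-3n}$. So $(s,p)\mapsto(q_1,p)$ has an inverse on a ball of radius $ce^{-6n}$, with $j$th derivatives $O(e^{3n(2j-1)})$. The corresponding segments stay within $Ce^{-3n}$ of the orbit of $\zeta$, so they start in $Z_n$.

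\medskip\noindent{\bf Step 3.} Glue the maps of Step 2 by a partition of unity at scale $\rho_n$. This gives a map $h_n$ on the $\rho_n/2$-neighbourhood of $\pi Z$, with $D^jh_n=O(\rho_n^{-j})$. By Step 1, all points of $Z_n$ over this neighbourhood satisfy $|q'-h_n(q_1,p)|\leq Ce^{-\Lambda n/4}$. In particular $|h_{n+1}-h_n|\leq Ce^{-\Lambda n/4}$. Interpolating with the derivatives of order $2j$ gives
$$|D^j(h_{n+1}-h_n)|\leq C\rho_n^{-j}e^{-\Lambda n/8}\ ,\qquad j\leq r+1,$$
on the $\rho_{n+1}/4$-neighbourhood of $\pi Z$.

Let $\psi_n$ be a cut-off at scale $\rho_n$ which equals $1$ on the $\rho_n/8$-neighbourhood of $\pi Z$ and is supported in the $\rho_n/4$-neighbourhood. With $n_0$ fixed and $n'=\lfloor c_0P/8\rfloor$, set
$$h=\psi_{n_0}h_{n_0}+\sum_{n_0\leq n<n'}\psi_{n+1}(h_{n+1}-h_n).$$
Its $C^{r+1}$ norm is bounded because $\Lambda>56(r+1)$. A point as in the statement lies in $Z_{n'}$ and is within $Ce^{-c_0P}<\rho_{n'}/8$ of $Z$. At its projection $h=h_{n'}$, so the error is at most $Ce^{-\Lambda n'/4}\leq e^{-c_1\Lambda P}$. \endofproof

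By Step 1, two points $z(\hat x)$, $x\in X^+$, with the same coordinate $q_1$ coincide. So we may shrink $X^+$, keeping its measure positive, to have these coordinates in a compact interval ${\mathcal J}$ with $0\notin{\mathcal J}$. For $X^-$ the reversed lemma gives a graph $p'=h^-(p_1,q)$.

\subsection{Blocks}

Let $P$ be large and $n_P=\lceil C\log P\rceil$. By Lemma 4.2(b), we can choose $C$ so that $x$ is $n_P$-plain on $[-P^2,P^2]$ with probability tending to $1$. By mixing, the set of such $x$ in $X^+\cap\sigma^{-P}X^-$ has measure at least $c$.

Let $J_1=\lceil10/\ep_1\rceil$. At the cost of a factor $P^{-C}$ in measure, we may prescribe the subwords of length $n_P$ starting at the positions $\lfloor iP/J_1\rfloor$, $0<i<J_1$. We call these subwords {\it flags}. The remaining words $w=x_{[0,P)}$ are called {\it cores}. For each core fix one sequence $x^w$ from which it came.

Let ${\bf e}$ be the word coding the transition of $\Gamma_0$, and let $L=\lceil4C_0n_P/\log\lambda\rceil$. A {\it block} is a word $\bw={\bf e}\,\gamma^Lw\,\gamma^L$, where $w$ is a core. All blocks have the same length $P+O(\log P)$, and
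\begin{equation}\label{weight}
\sum_{\bw}\mu[\bw]\geq P^{-C}.
\end{equation}
Let $\Sigma'$ be the subshift of all concatenations of blocks. From now on
$$b=e^{(5r+20)P}.$$

\stm{Lemma 5.3.} {\it There is an admissible form $\omega_1$, with $\|\omega_1-\omega\|_{C^{r+1}}\to0$ as $P\to\infty$, for which $|\Delta|\leq b^{-2}$ whenever the two pasts and the two futures are concatenations of whole blocks. It is obtained from $\omega$ by kicks supported within $C\lambda^{-L}$ of $(q^0,0)$.}

\pf{Proof.} By Lemma 2.1, the code of a point within $C\lambda^{-L}$ of $(q^0,0)$ has no $\bu$ in $[-2n_P,2n_P]$. So the cores do not meet small kicks supported there. The other parts of a block stay near $\Gamma$ or near $o$. Hence orbits in $\Sigma'$ meet such kicks only at the junctions of blocks.

Centre the coordinates $(q,p)$ at $(q^0,0)$, and put $(\tilde q,\tilde p)=(\sB_0q,\sB_0^{-T}p)$. Consider an outgoing stable manifold at a junction, just after the kicks. Over $|\tilde p|\leq\lambda^{-L/2}$ it is a graph $\tilde q=\nabla G(\tilde p)$, with $G$ bounded in $C^3$. After the transition and $L$ loops, its points are close to $z(\widehat{x^w})$ and follow $x^w$ on $[0,P]$, where $w$ is the next core. By Lemma 5.2 they satisfy
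$$\tilde q'=h_L(\tilde q_1,\tilde p)+O(e^{-c_1\Lambda P})\ ,\qquad h_L(\tilde q_1,\tilde p)=\lambda_*^{-L}h\big(\lambda^L\tilde q_1,\sA^{-L}(p^0+\tilde p)\big).$$
Set
$$H^+_t=\langle\tilde p',h_L(\tilde q_1,\tilde p_1,t\tilde p')\rangle\ ,\qquad G_t(\tilde p)=G(\tilde p_1,t\tilde p').$$
Then $e_t=\partial_tG_t-H^+_t(\nabla G_t,\tilde p)$ is $O(e^{-c_1\Lambda P})$ and has bounded $C^2$ norm. So $\nabla e_t=O(\delta)$ on half the ball, where $\delta=e^{-c_1\Lambda P/2}$. Along a trajectory of $H^+_t$, Hamilton's equations give
$$\frac d{dt}\big(\tilde q-\nabla G_t(\tilde p)\big)=-\nabla e_t(\tilde p)+O\big(|\tilde q-\nabla G_t(\tilde p)|\big).$$
By Gronwall's inequality, the preimage of the stable manifold under the time-one map of $H^+$ is within $O(\delta)$ of the graph of $\nabla G_0$. On that graph $\tilde q'=0$. Since $(\sB_0^{-1})_{11}=0$, it follows that $q_1=O(\delta)$ on the preimage. In the same way, $h^-$ yields a Hamiltonian $H^-$ whose time-one map sends every incoming unstable manifold into $\{p'=O(\delta)\}$.

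All junction points lie in the convex set
$$\Omega=\{|q|,|p|\leq C\lambda^{-L},\ \tilde q_1\in\lambda^{-L}{\mathcal J}'\},$$
where ${\mathcal J}'\not\ni0$ is a compact interval slightly larger than ${\mathcal J}$. Let $\psi$ be a cut-off at scale $\lambda^{-L}$ which equals $1$ on a $c\lambda^{-L}$-neighbourhood of $\Omega$ and vanishes near the origin. Define $\omega_1$ by letting the orbits undergo first $\psi H^-$ and then $\psi H^+$. For $j\leq r+1$, these have $C^j$ norms $O(\lambda^{jL}\lambda_*^{-L})$. So $\omega_1$ is admissible and tends to $\omega$, and the kicks move points by $o(\lambda^{-L})$.

Apply (\ref{area}) on the section between the two kicks. Take the unstable sides of the loop to be graphs over segments in $q$, and the stable sides to be graphs over segments in $p$. They stay in the region where $\psi=1$. At the four corners both $q_1$ and $p'$ are $O(\delta)$, and by the choice of the sides this holds along the whole loop. The form $p'\,dq'-q_1\,dp_1$ is a primitive of $d\omega|_D$. Hence $|\Delta|\leq C\delta\leq b^{-2}$, since $c_1\Lambda/2=125r$. \endofproof

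Let $\zz=z(\Sigma')$, computed for $\omega_1$. In $\Sigma'$ the word $\bu$ occurs with gaps $O(\log P)$. By Lemma 2.1, if $x\in\Sigma'$, every point within $e^{-P/2}$ of $z(x)$ is interior to a rectangle, and its codes agree with $x$ on $[-\ep_1P,\ep_1P]$. In particular such a point is not on $\Gamma$.

\stm{Lemma 5.4.} {\it Let $x,x'\in\Sigma'$ and $|z(x)-z(x')|\leq e^{-4P}$. Then the index $0$ has the same position in its block in $x$ and in $x'$. If this position is in the core, the two blocks are equal.}

\pf{Proof.} The sequences agree on $[-\ep_1P,\ep_1P]$. This interval contains several flags of $x$, and at least one of them lies inside a core of $x'$. A flag occurs in a core only at its prescribed position, which proves the first claim.

Now index by position in the two cores $w,w'$. Let $i$ be the given position and $\delta_t$ the difference of the orbits. On $[0,P]$ these are orbit segments for $\omega$ which follow $x^w$ and $x^{w'}$. Suppose that $w\neq w'$. By symmetry we may assume that they differ after $i$, for the first time at $j$. Then $i+\ep_1P<j<P-k_0$.

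Put $k=\min\{j,P-j\}$. Since $\ell\leq\ell_0$ at both ends of the cores, Lemma 5.1 applies. Let $\max\{i,k_1\}\leq t\leq j-m$. By (\ref{follow}), both orbits are then within
$$C\big(e^{-c_0\min\{t,\ep_1P\}}+e^{-c_0(j-t)}\big)$$
of $z_t(x^w)$, while $\ell(\sigma^tx^w)\leq\ell_0+\ep\min\{t,k+j-t\}$. So they lie in the charts. Using (\ref{cone2}) backwards from $j-m$ gives $e^{-12m}\leq Ce^{3P+\ep P}|\delta_i|$. This contradicts $|\delta_i|\leq e^{-4P}$. \endofproof

\section{Proofs of the Main Results}

\subsection{The upper bound}

\noindent{\it Proof of Theorem} 1.3. For $|a|\leq1\leq|b|$ we have the standard estimates (see \cite{PP})
\begin{equation}\label{LY}
\|\LL^n_{a+ib}h\|_0\leq Ce^{|a|n}\|h\|_0\ ,\qquad|\LL^n_{a+ib}h|_\theta\leq Ce^{|a|n}\big(|b|\,\|h\|_0+\theta^n|h|_\theta\big).
\end{equation}
For $a>0$ the factor $e^{|a|n}$ can be replaced by $e^{-a\tau_0n}$. Also $\|\LL_0^nh-\int h\,d\mu\|_0\leq C\theta_1^n(\|h\|_0+|h|_\theta)$ for some $\theta_1\in[\theta,1)$. Choose $B_0$ so that $\theta_1^N\leq|b|^{-2}$.

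Fix $\eta>0$ and take $k$ from Lemma 3.1. Let $\|h\|_{\theta,b}\leq1$ and $h_j=\LL_{ib}^jh$. The $L^2(\mu)$ norms of the $h_j$ decrease, so $\|h_j\|_2^2-\|h_{j+k}\|_2^2\leq2k/N$ for some $j\in[N,2N-k]$. For words $v$ of length $k$ set
$$c_v(w)=e^{-ib\tau_k(vw)}h_j(vw)\ ,\qquad W(w)=\sum_ve^{g_k(vw)}|c_v(w)-h_{j+k}(w)|^2 .$$
As $h_{j+k}$ is the weighted mean of the $c_v$, we have $\int W\,d\mu=\|h_j\|_2^2-\|h_{j+k}\|_2^2\to0$.

Let $x=y.w$, $n$, $\dd$ and $v$ be as in Lemma 3.1. Let $v_0$ consist of the last $k$ symbols of $y$, and let $w'\in\dd$. Expand $c_v(w)$ as a sum over the preimages $uvw$, where $u$ has length $j$. Replacing $w$ by $w'$ changes the weights by a factor $1+O(\theta^n)$ and the values of $h$ by $O(|b|\theta^N)$. It changes $\tau_{j+k}(uvw)$ by
$$\Phi+\Delta(y,y';w,w')+O(\theta^N),$$
where $y'$ is any past ending with $uv$, and $\Phi=\sum_{i<0}[\tau(\sigma^i(y.w'))-\tau(\sigma^i(y.w))]$. The same holds for $v_0$. So, with errors at most $\eta+o(1)$,
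$$c_{v_0}(w')\approx e^{-ib\Phi}c_{v_0}(w)\ ,\qquad c_v(w')\approx-e^{-ib\Phi}c_v(w).$$
Subtracting gives
$$|h_{j+k}(w)|\leq\eta+o(1)+C(k)\big(\sqrt{W(w)}+\sqrt{W(w')}\,\big).$$
The mean of $W$ over $\dd$ is at most $C(k)W^*(w)$, where $W^*$ is the maximal function of $W$ over cylinders. By Doob's inequality $W^*\to0$ in measure, uniformly in $h$. Thus $\|h_{2N}\|_1\leq2\eta+o(1)$, and $\eta$ is arbitrary.

Now $\|h_{3N}\|_0\leq\|\LL_0^N|h_{2N}|\,\|_0\to0$, and (\ref{LY}) gives $\|h_{4N}\|_{\theta,b}\to0$. The argument works with the same $N$ when $b$ is changed by a bounded amount. So the entire functions $\xi\mapsto\LL^{4N}_{ib+\xi/N}$ tend to $0$ on the imaginary axis. By (\ref{LY}) they are bounded on compact sets. Vitali's theorem, applied to matrix coefficients, shows that they tend to $0$ uniformly on compact sets. \endofproof

\pf{Proof of Theorem} 1.1. We use the Laplace transform, as in \cite{Po} and \cite{D}. Let $\|A\|_\alpha,\|B\|_\alpha\leq1$. View the suspension as the quotient of $\Sigma\times\R$ by $(x,s)\mapsto(\sigma x,s-\tau(x))$. By a partition of unity, $A$ is the sum of the translates of a H\"older function $A_0(x,s)$ of compact support.

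Given an integer $k$, replace $A_0$ by a function which is smooth in $s$ and depends only on $x_{[-k,k]}$, with error $Ce^{-ck}$. Then replace it by its translate $A_0(\sigma^kx,s-\tau_k(x))$, which has the same sum of translates. Now $A_0$ depends only on the future, it is supported in $|s|\leq Ck$, and $\hat A(x,\xi)=\int e^{-\xi s}A_0(x,s)\,ds$ has Lipschitz norm at most $Ce^{Ck}(1+|\xi|)^{-3}$ for $|{\rm Re}\,\xi|\leq1$. Do the same with $B$. For $t\geq Ck$ the modified functions satisfy
\begin{align*}
\bar\tau\int A\cdot(B\circ\phi_t)\,d\nu_F&=\sum_{n\geq0}\iint A_0(x,s)B_0(\sigma^nx,s+t-\tau_n(x))\,ds\,d\mu\\
&=\frac1{2\pi i}\int_{{\rm Re}\,\xi=1}e^{\xi t}\int\hat B(\cdot,\xi)\,(I-\LL_\xi)^{-1}\hat A(\cdot,-\xi)\,d\mu\,d\xi .
\end{align*}
Since the flow is mixing, the only singularity of the resolvent in ${\rm Re}\,\xi\geq0$ is a simple pole at $0$ \cite{PP}. It contributes the product of the means.

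Fix $K'>0$ and write $b={\rm Im}\,\xi$. By Theorem 1.3 and (\ref{LY}), for some $\delta>0$ we can move the contour to ${\rm Re}\,\xi=-\min\{\delta,K'/\log(2+|b|)\}$, the resolvent being $O(b^2)$ for large $|b|$ in the region crossed. Since
$$e^{-K't/\log(2+|b|)}(2+|b|)^{-1}\leq e^{-2\sqrt{K't}},$$
we obtain $|\Cor_t(A,B)|\leq C(K')\big(e^{-ck}+e^{Ck-2\sqrt{K't}}\big)$. The constants in the exponents do not depend on $K'$. Take $k=\lfloor\sqrt{K't}/C\rfloor$ and then $K'$ large. \endofproof

\subsection{The lower bound}

Fix a non-zero smooth function $\varsigma\geq0$ supported in $(0,\tau_0)$, and let $\kappa(u)=\int\varsigma(s)\varsigma(s+u)\,ds$. Given a cylinder $\cc$ and $b,t>1$, define for $\omega\in\uu$
$$\II(\omega)=\sum_{n\geq1}\int_{\cc\cap\sigma^{-n}\cc}\kappa(t-\tau_n)\,e^{ib\tau_n}\,d\mu .$$
Set $J=\lceil4(5r+20)/c_0\rceil$.

\stm{Proposition 6.1.} {\it Let $\omega$ be good and $\eta>0$. There is $c>0$ such that for every large $P$ there exist a good form $\omega'$ with $\|\omega'-\omega\|_{C^{r+1}}<\eta$, a cylinder $\cc$ depending on the coordinates in $[-2JP,2JP]$, and $t\in[cP^2/\log P,P^2]$ such that, with $b=e^{(5r+20)P}$,}
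\begin{equation}\label{big}
|\II(\omega')|>e^{-P/2}\mu(\cc)^2 .
\end{equation}

\pf{Proof.} We use the objects of Sect.~5.3. In Steps 1--3, $z$ and $\tau$ refer to $\omega_1$.

\medskip\noindent{\bf Step 1.} {\it The lengths of the blocks.} Fix a block $\bw_*$, and let $T_*$ be the period of the orbit $\bw_*^\infty$. For a finite concatenation $W$ of blocks, let $E(W)$ be the limit as $j\to\infty$ of the time which the orbit $\bw_*^\infty W\bw_*^\infty$ spends on $\bw_*^jW\bw_*^j$, minus $2jT_*$. Then $E(WW')-E(W)-E(W')$ is the temporal distance of the pasts $\bw_*^\infty W$, $\bw_*^\infty$ and the futures $W'\bw_*^\infty$, $\bw_*^\infty$.

Let $\cc$ be the cylinder $\bw_*^J.\bw_*^J$. If $x\in\cc\cap\sigma^{-n}\cc$ and $x_{[0,n)}=\bw_1\cdots\bw_k$, then Lemma 5.3 gives
\begin{equation}\label{add}
\tau_n(x)=E(\bw_1\cdots\bw_k)+O(e^{-c_0JP})=\sum_iE(\bw_i)+O(kb^{-2}).
\end{equation}
Choose $\varphi_{\bw}\in[0,2\pi)$ with $bE(\bw)+\varphi_{\bw}\in2\pi\Z$.

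\medskip\noindent{\bf Step 2.} {\it Two functions.} Let $\rho=e^{-5P}$, and let $\zz_{\bw}\subset\zz$ be the set of points at the middle of the core of a block $\bw$. By Lemma 5.4 there is a smooth function $\varphi$ on $D$ which equals $\varphi_{\bw}$ within $\rho$ of $\zz_{\bw}$ and vanishes at distance $\geq2\rho$ from all these sets. Let $C_2/2\geq2$ be a Lipschitz constant for the maps $\pp$. Take a smooth $\psi:D\to[0,1]$ which equals $1$ where $2\rho\leq\dist(\cdot,\zz)\leq C_2\rho$, and vanishes where this distance is $\leq\rho$ or $\geq2C_2\rho$. Both functions can be chosen with $C^j$ norms $O(\rho^{-j})$. Write $\varphi_n(x),\psi_n(x)$ for their sums over $z_0(x),\dots,z_{n-1}(x)$.

Let $x\in\cc\cap\sigma^{-n}\cc$ and $\psi_n(x)<1$. The point $z_0(x)$ is within $\rho$ of $\zz$. By induction, each $z_i(x)$ with $i<n$ is within $2\rho$ of a point $z(x^{(i)})$, $x^{(i)}\in\Sigma'$, and $x_i=x^{(i)}_0$. This also holds for $i=n$, and we can take $x^{(0)}=x^{(n)}=\bw_*^\infty.\bw_*^\infty$. Lemma 5.4 applies to each pair $\sigma x^{(i)},x^{(i+1)}$. Hence $x_{[0,n)}$ is a concatenation $W$ of whole blocks. The segment is then within $\rho$ of the orbit $\bw_*^\infty.W\bw_*^\infty$. By (\ref{add}), every $x\in\cc\cap\sigma^{-n}\cc$ with $n\leq P^3$ therefore satisfies one of the following:

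(i) $x_{[0,n)}$ is a concatenation of blocks, $\psi_n(x)=0$ and $b\tau_n(x)+\varphi_n(x)\in2\pi\Z+O(e^{-P})$;

(ii) $\psi_n(x)\geq1$.

\medskip\noindent{\bf Step 3.} {\it Averaging.} For $|\xi|\leq e^P$ let $\omega^\xi$ be obtained from $\omega_1$ by the kick $H=-b^{-1}(\varphi+\xi\psi)$. We have $\|H\|_{C^{r+1}}=O(e^{-14P})$ and $\|H\|_{C^1}=O(b^{-1}e^{6P})$, so $\omega^\xi$ is admissible. Within $\rho$ of $\zz$ we have $dH=0$, so the kicks $\varepsilon H$, $0\leq\varepsilon\leq1$, do not move $\zz$. For $x\in\cc$ the points $z_i(x)$ with $|i|\leq JP/2$ stay in this region. So (\ref{stab}) gives $|\partial_\varepsilon z_0(x)|\leq C\|H\|_{C^1}e^{-c_0JP/2}$.

Integrate (\ref{var}). The motion of the points $z_i$ contributes $O(n\|H\|_{C^1}^2)$, and we find that the return times of $\omega^\xi$ satisfy
$$b\tau_n^\xi=b\tau_n+\varphi_n+\xi\psi_n+O(e^{-P})\quad\mbox{on }\cc\cap\sigma^{-n}\cc\ ,\quad n\leq P^3 .$$
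In case (ii) the mean of $e^{i\xi\psi_n}$ over $|\xi|\leq e^P$ has modulus at most $e^{-P}$. Also $\mu(\cc\cap\sigma^{-n}\cc)\leq C\mu(\cc)^2$ for $n>4JP$. Hence, for $5JP\leq t\leq P^2$, the mean of $\II(\omega^\xi)$ equals
$$S(t)+O\big(P^2e^{-P}\mu(\cc)^2\big)\ ,\qquad S(t)=\sum_n\int_{\rm (i)}\kappa(t-\tau_n)\,d\mu ,$$
where the integral is over the sequences satisfying (i).

By (\ref{weight}), the sequences in (i) with exactly $k$ blocks have measure at least $P^{-Ck}\mu(\cc)^2$. For $k=\lfloor c'P/\log P\rfloor$ with $c'$ small, this is at least $e^{-P/4}\mu(\cc)^2$. On these sequences $\tau_n\asymp kP$. Averaging over $t$, we find $t\in[cP^2/\log P,P^2]$ with $S(t)\geq cP^{-2}e^{-P/4}\mu(\cc)^2$. So one of the forms $\omega_2=\omega^\xi$ has $|\II(\omega_2)|>2e^{-P/2}\mu(\cc)^2$.

\medskip\noindent{\bf Step 4.} {\it Return to a good form.} The return time is a Lipschitz function of the form in the $C^{r+1}$ norm, and $\mu(\cc)\geq e^{-CP}$. So there is $C_3$ such that (\ref{big}) survives the random kick of Lemma 4.3, applied to $\omega_2$ with $a=e^{-C_3P}$. It remains to make $\E\chi_1<2$.

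Let $\chi<2$ be the value of $\chi_1$ for $\omega$. Take $N=KP$, with a fixed integer $K$ such that $C_1C_3/K<2-\chi$. Suppose that $x$ is $n_P$-plain on $[-P^2,P^2]$. Then its orbit misses the kicks of Lemma 5.3 for $|i|\leq P^2/2$, and the later kicks are $O(e^{-P})$ in $C^2$. By (\ref{stab}), the $N$ matrices whose product defines $\Theta_N(x)$ differ from those of $\omega$ by $O(e^{-P})$.

Outside a set of measure $o(1)$, (\ref{osel}) holds for $\omega$ with a uniform error $o(N)$, for all $0\leq i\leq j\leq N$. Expanding the perturbed product, we see that it differs from the original one by at most
$$e^{-\chi N+o(N)}\big((1+e^{-P+o(N)})^N-1\big)\leq e^{-\chi N-P/2}.$$
So its norm is $e^{-\chi N+o(N)}$. Since always $\log\Theta_N\geq-CN$, (\ref{rand}) gives
$$\E\chi_1\leq\chi+C_1C_3/K+o(1)<2 .$$
Thus some value $\omega'$ of the random form is good. All the perturbations used tend to $0$ in $C^{r+1}$ as $P\to\infty$. \endofproof

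\pf{Proof of Theorem} 1.2. Starting from a good form, apply Proposition 6.1 repeatedly. At stage $j$ we have $t_j\log t_j\geq c_jP_j^2$, with $c_j$ fixed before $P_j$. So we can choose $P_j\geq j$ with
\begin{equation}\label{fast}
\varpi(t_j)\sqrt{t_j\log t_j}\geq jP_j .
\end{equation}
Condition (\ref{big}) is open. Using nested closed balls, we obtain a $C^{r+1}$ limit form in $\uu$ which satisfies (\ref{big}) for every $j$. Its Reeb flow $\phi_t$ is a $C^r$ contact Anosov flow.

There is a H\"older orbit equivalence $\Psi$ from $\phi_t$ to the model flow $\phi^*_t$, with $\Psi\phi_tz=\phi^*_{\alpha(z,t)}\Psi z$ and $\alpha(\cdot,1)$ H\"older \cite{KH}. The H\"older function $F(z)=\int_0^{\alpha(z,1)}F_*(\phi^*_s\Psi z)\,ds$ has the same integrals over closed orbits as $F_*$. By Liv\v sic's theorem the induced potentials on $\Sigma$ are cohomologous. Hence $\nu_F$ is the suspension of $\mu$.

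Consider stage $j$ and drop the index. Set $A(\phi_sz(x))={\bf 1}_{\cc}(x)\varsigma(s)e^{ibs}$ for $0\leq s<\tau(x)$. Then
$$\int A\cdot(\bar A\circ\phi_t)\,d\nu_F=\bar\tau^{-1}e^{-ibt}\,\II\ ,\qquad\Big|\int A\,d\nu_F\Big|\leq C\mu(\cc)/b .$$
So $|\Cor_t(A,\bar A)|\geq e^{-CP}$. From here on the constants do not depend on $j$.

Let $n\geq8JP$. If $\bu$ occurs in both $x_{[-n,-n/2]}$ and $x_{[n/2,n]}$, then by Lemma 2.1 the function $A$ is $Cb$-Lipschitz on the ball of radius $e^{-Cn}$ about $\phi_sz(x)$. The other $x$ have measure $O(e^{-cn})$, by Lemma 4.2(b). Mollifying $A$ at scale $e^{-Cn}$ therefore changes it by $O(be^{-cn})$ in $L^1(\nu_F)$. Taking for $n$ a large multiple of $P$, we get $A_j\in C^\infty(M)$ with
$$|\Cor_{t_j}(A_j,\bar A_j)|\geq e^{-CP_j}\ ,\qquad\|A_j\|_{C^k}\leq e^{C(k)P_j}\quad\mbox{for all }k.$$
By (\ref{fast}), the bilinear forms $e^{\varpi(t_j)\sqrt{t_j\log t_j}}\,\Cor_{t_j}$ are not equicontinuous on the Fr\'echet space $C^\infty(M)$. By the Banach--Steinhaus theorem they are unbounded at some pair $(A,B)$. \endofproof

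\section{Temporal distance estimates on cylinders}

Here we prove Lemma 3.1. We use (\ref{area}) and the following estimate (\cite{KB}, \cite[Lemma B.7]{L}). There is $\vartheta>0$ such that if two sides of the loop have displacement vectors $u,v$ from their common corner, then
\begin{equation}\label{liv}
\pm\Delta=d\omega(u,v)+O\big((|u|+|v|)^{2+\vartheta}\big).
\end{equation}
Indeed, since $E^u$ and $E^s$ are H\"older, the loop is within $O((|u|+|v|)^{1+\vartheta})$ of a parallelogram.

Let $E^u_1,E^s_1$ be the Oseledets spaces of $\pm\chi_1$, and denote components in them by a superscript $(1)$. By invariance, $d\omega$ pairs these two spaces non-degenerately. Let $\chi'>\chi_1$ be the smaller of $2\chi_1$ and the next distinct exponent, if there is one. Fix $\ep$ very small compared with $\chi'-\chi_1$ and $\vartheta\chi_1$. Let $Q\subset\Sigma$ be a Pesin set for $\ep$, of measure close to $1$, such that $z(Q)$ is at a positive distance from the boundaries of the rectangles. Multiplicative constants below may depend on $Q$.

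Let $x,\sigma^nx\in Q$ and let $s>0$ be small. Take $\zeta$ on the local unstable manifold of $z_n(x)$ and $\zeta'$ on the local stable manifold of $z_0(x)$, both at distance $O(s)$. They have the form $z_n(y.w')$ and $z_0(y'.w)$, where $w'$ agrees with $w$ on $[0,n]$. Put $u_t=\pp^{t-n}\zeta-z_t(x)$ and $v_t=\pp^t\zeta'-z_t(x)$. By Pesin's stable manifold theorem,
$$|u_{n-t}|+|v_t|\leq Cs\,e^{-(\chi_1-O(\ep))t}.$$
Let $m=\lfloor n/2\rfloor$, and sum the errors in $u_{t-1}=d\pp^{-1}u_t+O(|u_t|^2)$ in each Oseledets space. In $E^u_1$, the error made at time $n-t$ has size $O(s^2e^{-(\chi_1-O(\ep))t})$ when transported to time $n$, and these terms are summable. The faster spaces contract at rate at least $\chi'$, and the stable component of $u_m$ is $O(|u_m|^2)$. Hence
$$d\pp^{n-m}u^{(1)}_m=u^{(1)}_n+O(s^2)\ ,\qquad|u_m-u^{(1)}_m|\leq Ce^{-(\chi'-O(\ep))n/2},$$
and symmetrically for $v_m$.

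Let $\bb(u,v)=d\omega(d\pp^{-n}u,v)$ on $E^u_1(z_n(x))\times E^s_1(z_0(x))$. For large $n$ we have $\|\bb\|\asymp\Theta_n(x)\geq ce^{-(\chi_1+O(\ep))n}$. Applying (\ref{liv}) at time $m$ gives
\begin{equation}\label{bil}
\pm\Delta(y,y';w,w')=\bb(u^{(1)}_n,v^{(1)}_0)+\|\bb\|\big(O(s^3)+O(e^{-cn})\big).
\end{equation}

Let $n=n(x)$ be the least integer with $|b|\Theta_n(x)\leq s^{-2}$. Then $|b|\Theta_n(x)\asymp s^{-2}$, and $n\to\infty$ uniformly with $|b|$. For any $x'$ we have $\Theta_{n+j}(\sigma^{-n-j}x')\leq Ce^{-c_0j}\Theta_n(\sigma^{-n}x')$. So the number of $n$ with $n(\sigma^{-n}x')=n$ is at most a constant $C'$ independent of $Q,s,b$. By invariance of $\mu$,
$$\mu\{x:\sigma^{n(x)}x\notin Q\}\leq C'\mu(\Sigma\setminus Q).$$
Thus we can fix $Q$ so that $x,\sigma^{n(x)}x\in Q$ outside a set of measure $\eta$.

For such $x$, choose $\zeta,\zeta'$ with $|b\,\bb(u^{(1)}_n,v^{(1)}_0)|=\pi$. By (\ref{bil}), $|b\Delta|=\pi+O(s)+o(1)$. This persists if $\zeta$ and $\zeta'$ move by at most $s^2$ in their manifolds. If instead $|v_0|\leq s^2$, then $b\Delta=O(s)+o(1)$. Take $s$ small, and then $k$ with $Ce^{-c_0k}\leq s^2$. The codes of $\zeta$ and $\zeta'$ supply $\dd$ and $v$. \endofproof

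\section{Random perturbations}

Here we prove Lemma 4.3. In Sects.~8.1 and 8.2 the constants do not depend on $\omega$, $a$ or $\beta$.

\subsection{The random kick and isolated visits}

For each large $k$, cover $\frac12B_*$ by $O(2^{2dk})$ balls of radius $2^{-k-2}$, and set $a_k=ae^{-k^2}$. For each centre $z_*$ choose, independently and uniformly, a matrix $S\in Sp(2d,\R)$ within $a_k$ of the identity and a vector $v\in\R^{2d}$ with $|v|\leq a_k$. The map $z\mapsto z_*+S(z-z_*)+v$ is generated by a quadratic polynomial. Cutting off this polynomial gives an {\it elementary kick}, which equals the affine map on $B(z_*,2^{-k})$, is supported in $B(z_*,3\cdot2^{-k})$, and has $C^j$ norm $O(2^{jk}a_k)$.

Run all elementary kicks one after another, smaller scales first, giving each a time interval of length at least $2^{-Ck}$. Since $a_k$ decreases faster than any exponential, this defines a smooth Hamiltonian $H$ with $\|H\|_{C^j}\leq C(j)a$.

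Let $x$ be $n$-plain on a finite interval $I$, with $n$ large. Let $x^I$ be a fixed extension of $x_I$ by $\gamma^\infty$ on both sides, through shortest connecting words. Suppose that $\bu$ is centred at $j\in I$, at distance at least $7n$ from the ends of $I$. By Lemma 2.1, the code of any point within $e^{-6C_0n}$ of $z_j(x^I)$ has central word $x_{[j-5n,j+5n]}$. A copy of this word in $x^I$ cannot extend more than $2n$ beyond $I$, because $\gamma^\infty$ has no $\bu$. By plainness there is only one copy. So all other points $z_i(x^I)$ are at distance at least $e^{-6C_0n}$ from $z_j(x^I)$, for all values of the parameters.

Take $k\asymp n$ with $10\cdot2^{-k}<e^{-6C_0n}$. Choose a ball of scale $k$ which contains $z_j(x^I)$ when the kicks of all scales $k'\geq k$ are switched off. These kicks move orbits by much less than $2^{-k}$. Hence the orbit meets the chosen elementary kick exactly once, in the region where it is affine.

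Condition on all other parameters. At the moment of this kick, let $W^u,W^s$ be the local invariant manifolds of the orbit obtained with this kick switched off. The true orbit consists of the past of a point $\zeta_-\in W^u$ and the future of a point $\zeta_+\in W^s$, where
\begin{equation}\label{match}
\zeta_+=z_*+S(\zeta_--z_*)+v .
\end{equation}
Both points range in balls of radius $Ca_k$. By transversality, for fixed $S$ the correspondence $v\leftrightarrow(\zeta_-,\zeta_+)$ has bounded first and second derivatives in both directions. So the law of $(S,\zeta_-,\zeta_+)$ is at most $C$ times a product of uniform probability measures on balls of radius comparable with $a_k$.

\subsection{The least exponent}

Set
$$D_N(x)=\log\Theta_N(\sigma^{-N}x)+\log\Theta_N(x)-\log\Theta_{2N}(\sigma^{-N}x)\in[0,CN].$$
Let $N\geq N_0$ and $n=\lceil N^{1/4}\rceil$, and let $I$ be $[-N^2,N^2]$ or $[0,N^2]$. We claim that
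\begin{equation}\label{weg}
\E\,D_N(x^I)\leq C\big(\log(1/a)+\sqrt N\,\big)\quad\mbox{if $x$ is $n$-plain on $I$.}
\end{equation}
Use Sect.~8.1 with $j\in[7n,8n]$. Moving the splitting time from $0$ to $j$ changes $D_N$ by $O(n)$.

Let $E_-=T_{\zeta_-}W^u$ and $E_+=T_{\zeta_+}W^s$. Identify $E^u$ at time $N$ with the quotient by $E^s$. The inverse derivative from time $N$ to time $-N$ then factors as $U_-Y(S)U_+$. Here $U_+$ takes values in $\R^{2d}/E_+$, the map $U_-$ is defined on $E_-$, and $Y(S)$ is the inverse of the map $E_-\to\R^{2d}/E_+$ induced by $S$. For fixed $\zeta_\pm$, the maps $U_\pm$ do not depend on $S$, and their norms are comparable with the values of $\Theta$ on the two halves. With suitable unit singular vectors $e_\pm$ of $U_\pm$,
$$\|U_-Y(S)U_+\|\geq\|U_-\|\,\|U_+\|\,|\langle e_-,Y(S)e_+\rangle| .$$
The symplectic maps preserving the uniformly transverse Lagrangian spaces $E_\pm$ induce all of $GL(E_-)$. So the gradient of $S\mapsto\langle e_-,Y(S)e_+\rangle$ is bounded below near the identity, and its second derivatives are bounded. The mean of $\big|\log|\langle e_-,Y(S)e_+\rangle|\big|$ over $S$ is therefore at most $C\log(1/a_k)$. Since $k^2\leq C\sqrt N$, this proves (\ref{weg}).

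For $I=[-N^2,N^2]$, the matrices along $x$ and $x^I$ on $[-N,N]$ differ by $O(e^{-c_0N^2/2})$. So $|D_N(x)-D_N(x^I)|\leq C$. Together with Lemma 4.2(b), this gives $\E\int D_N\,d\mu\leq C(\log(1/a)+\sqrt N)$. Now (\ref{rand}) follows from the identity
$$\chi_1=-\frac1N\int\log\Theta_N\,d\mu+\sum_{i\geq0}\frac1{2^{i+1}N}\int D_{2^iN}\,d\mu .$$

\subsection{Condition (G3)}

Use (\ref{weg}) with $I=[0,N^2]$. It gives $\E\int D_N(\hat x)\,d\mu=o(N)$, the integral being over the $x$ whose future begins with $\gamma$. By Fatou's lemma, almost surely $\liminf D_N(\hat x)/N=0$ for almost every such $x$. Moreover, $\hat x$ is forward asymptotic to $x$. So Lemma 4.2(c), submultiplicativity and Birkhoff's theorem for the continuous function $\log\Theta^{(2)}_{N_0}$ give $\Theta^{(2)}_N(\hat x)=O(e^{-\Lambda N})$ almost everywhere.

Suppose that a unit vector $v\in V$ at $z(\hat x)$ satisfies $|d\pp^Nv|=O(e^{3N})$. Then $\Theta_N(\hat x)\geq ce^{-3N}$. Along $\gamma$ we have $\Theta_N(\sigma^{-N}\hat x)\geq ce^{-N}$. For every unit vector $u\in E^u(z_N(\hat x))$,
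$$|v\wedge d\pp^{-N}u|=O(e^{-(\Lambda-3)N}).$$
So, up to this error, $d\pp^{-N}u$ is a bounded multiple of $v$. Since $|d\pp^{-N}v|=O(e^{-2\Lambda N})$, we get $\Theta_{2N}(\sigma^{-N}\hat x)=O(e^{-(\Lambda-3)N})$. Thus $D_N(\hat x)\geq(\Lambda-7)N-C$, a contradiction.

\subsection{Condition (G2)}

For large $m$, let $I=[-20m/c_0,20m/c_0]$ and $n=\lceil m^{1/4}\rceil$. Let ${\mathcal W}_m$ be the set of $n$-plain words $x_I$ with $\mu[x_I]\geq e^{-m}$. It has at most $e^m$ elements.

Take two of them, $x_I$ and $x'_I$, which agree on $[-m,-1]$ and differ at $0$. Use Sect.~8.1 for $x$, with $j\in[0,n]$. We claim that the orbit of $(x')^I$ misses the chosen elementary kick. Otherwise $(x')^I$ contains a copy of $x_{[j-5n,j+5n]}$. The part of this copy equal to $x_{[-n,-1]}=x'_{[-n,-1]}$ lies in $I$. By plainness of $x'$ the copy is not shifted, which forces $x_0=x'_0$. This proves the claim.

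Fix all parameters except the translation $v$ in (\ref{match}). Then $z_{-m}((x')^I)$ is constant, and $v\mapsto z_{-m}(x^I)$ has bounded second derivatives. Consider the event
\begin{equation}\label{event}
\|\partial_vz_{-m}(x^I)\|\geq e^{-3m}\quad\mbox{and}\quad|z_{-m}(x^I)-z_{-m}((x')^I)|\leq e^{-10m}.
\end{equation}
Divide the range of $v$, whose radius is $e^{-o(m)}$, into cubes of side $ce^{-3m}$. On a cube meeting (\ref{event}), some partial derivative of some coordinate of $z_{-m}(x^I)$ has modulus at least $ce^{-3m}$ throughout. So the event has relative measure $O(e^{-10m+6m})$ in that cube. There are at most $e^{2m}$ pairs of words. By the Borel--Cantelli lemma, almost surely none of the events (\ref{event}) occurs for large $m$.

Fix such a value of the parameters, with $\chi_1<2$. Let $m(x)$ be the least integer, above a large threshold, such that for all $m\geq m(x)$,
$$x_I\in{\mathcal W}_m\qquad\mbox{and}\qquad\Theta_m(\sigma^{-m}x)\geq e^{-2m}.$$
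Let $\eta>0$. For almost every $x$, these conditions hold at $\sigma^jx$ for all large $|j|$ and all $m\geq\eta|j|$. Indeed, plainness follows from Lemma 4.2(b) and the Borel--Cantelli lemma. The bound on the measure follows from Lemma 4.2(a), the Gibbs property and Birkhoff's theorem. The bound on $\Theta_m$ follows from (\ref{osel}). Thus $m(\sigma^jx)=o(|j|)$.

Finally, let $x,x',m$ be as in (G2). Passing to $x^I$ and $(x')^I$ changes the points and the matrices on $[-m,n]$ by $O(e^{-19m})$. By (\ref{match}),
$$\|\partial_vz_{-m}(x^I)\|\geq ce^{-Cn}\Theta_m(\sigma^{-m}x^I)\geq e^{-3m}.$$
Since (\ref{event}) does not occur, $|z_{-m}(x)-z_{-m}(x')|\geq e^{-11m}$. This proves (G2).

The same arguments apply to the reversed flow, and Lemma 4.3 is proved. \endofproof

\end{document}
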